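\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bR}{\mathbf{R}}

\begin{document}

\title[Ricci pinched manifolds]{Classification of Ricci pinched manifolds with almost nonnegative complex sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

S.~Brendle and R.~Schoen \cite{BS2} classified the compact, locally irreducible manifolds $M$ of dimension $n \geq 4$ for which $M \times \mathbb{R}^2$ has nonnegative isotropic curvature. Such a manifold is diffeomorphic to a spherical space form, unless its universal cover is a symmetric space or a K\"ahler manifold biholomorphic to $\mathbb{CP}^m$. In this paper, we allow the curvature condition to fail by an amount which is small compared with the scalar curvature at the same point. We assume no bound on the curvature, the diameter, or the volume.

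Let $\cC$ be the cone of algebraic curvature tensors with nonnegative complex sectional curvature, that is, $R(z,w,\bar z,\bar w) \geq 0$ for all complex vectors $z,w$. The product $M \times \mathbb{R}^2$ has nonnegative isotropic curvature if and only if the curvature tensor of $M$ lies in $\cC$ at each point. Let $I$ be the curvature tensor of the unit sphere. We study the pointwise, scale invariant conditions
\begin{equation}
\label{hyp}
\Ric \geq \alpha \, \scal \, g \geq 0, \qquad R + \varepsilon \, \scal \, I \in \cC.
\end{equation}

By a \textit{model space} we mean a Riemannian product $E = E_1 \times \hdots \times E_k$, together with Killing fields $\zeta_1,\hdots,\zeta_b$ on the first $b$ factors ($0 \leq b \leq k$), of the following kind:
\begin{itemize}
\item For $j \leq b$, there are two options. Either $E_j$ is a round sphere of odd dimension at least $3$, and $\zeta_j$ has no zeros. Or $E_j$ is the simply connected circle bundle over an irreducible Hermitian symmetric space of compact type, with a homogeneous connection metric, and $\zeta_j$ generates the circle action.
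\item For $j > b$, $E_j$ is a simply connected, irreducible, non-Hermitian symmetric space of compact type.
\end{itemize}
We write $\mathfrak{r}$ for the span of $\zeta_1,\hdots,\zeta_b$. We prove the following:

\begin{theorem}
\label{main}
Given $n \geq 4$ and $\alpha > 0$, there exists $\varepsilon > 0$ with the following property. If $M$ is a compact, non-flat Riemannian manifold of dimension $n$ satisfying (\ref{hyp}), then $M$ is diffeomorphic to $E/L$, where $E$ is a model space and $L$ is a compact group of isometries which acts freely on $E$ and whose identity component is a torus.
\end{theorem}

In the simply connected case, we can say exactly which quotients occur as $\varepsilon \to 0$:

\begin{theorem}
\label{sharp}
Let $M_i$ be a sequence of compact, simply connected manifolds of dimension $n \geq 4$.
\begin{itemize}
\item[(i)] Suppose that $M_i$ carries a non-flat metric satisfying (\ref{hyp}), with $\alpha$ fixed and $\varepsilon = \varepsilon_i \to 0$. Then there exist a model space $E$ and a torus $\mathbb{T} \subset \Isom(E)$ such that, along a subsequence, $M_i$ is diffeomorphic to $E/T_i$. Here $T_i \subset \mathbb{T}$ is a subtorus acting freely, and $\Lie(T_i) \to \mathfrak{r}$.
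\item[(ii)] Conversely, if $M_i = E/T_i$ is such a sequence, then for large $i$ the manifold $M_i$ carries a non-flat metric satisfying (\ref{hyp}), with $\alpha$ fixed and $\varepsilon = \varepsilon_i \to 0$.
\end{itemize}
\end{theorem}

If the sectional curvatures are pinched, then only the spaces of rank one remain:

\begin{corollary}
\label{pinched}
Given $n \geq 4$ and $\delta > 0$, there exists $\varepsilon > 0$ such that every compact, non-flat $n$-manifold with $K \geq \delta \, \scal \geq 0$ and $R + \varepsilon \, \scal \, I \in \cC$ is diffeomorphic to a locally symmetric space of positive curvature. In particular, this holds if $0 \leq K(\pi_1) \leq (4+\varepsilon(n)) \, K(\pi_2)$ for all two-planes $\pi_1,\pi_2$ at the same point.
\end{corollary}

The closest earlier results require global bounds. P.~Petersen and T.~Tao \cite{PTao} treated simply connected manifolds with $1/4-\varepsilon \leq K \leq 1$. R.~Bamler, E.~Cabezas-Rivas, and B.~Wilking \cite[Corollary 3]{BCW} showed that a compact manifold with diameter at most $D$, volume at least $v$, and $R + \varepsilon(n,D,v) \, I \in \cC$ admits a metric with $R \in \cC$. They also treated several other cones.

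In our setting the latter conclusion is false, because collapsing occurs. For example, let the circle act on $S^3 \times S^5$ with weight $i$ on $\mathbb{C}^2$ and weight $i^2+1$ on $\mathbb{C}^3$. The quotients satisfy $H^4(M_i;\mathbb{Z}) = \mathbb{Z}/i^2$, and part (ii) of Theorem \ref{sharp} applies to them. On the other hand, only finitely many compact, simply connected $7$-manifolds admit a metric with $R \in \cC$. These quotients are well known; see \cite{WZ} and, in connection with almost nonnegative curvature operator, \cite{HST} and \cite{Lott}.

The first condition in (\ref{hyp}) cannot be relaxed to $\Ric > 0$. Indeed, the product of any compact manifold with a sufficiently small two-sphere satisfies the second condition, and there are four-manifolds with $\Ric > 0$ and arbitrarily large second Betti number \cite{SY}. We expect Theorem \ref{main} to remain true if $\cC$ is replaced by the larger cone defined by nonnegative isotropic curvature on $M \times \mathbb{R}$. We have not been able to prove this. Our constant $\varepsilon$ is not effective.

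The proof starts by locating the smallest scale at which $M$ is curved. In Section 2, we show that the Ricci flow smooths the metric at this scale and nearly preserves (\ref{hyp}).

The diameter might still be large compared with this scale. In Section 3, we exclude the noncompact limit which would then arise. Compactness theorems of this type were proved in \cite{NW}, \cite{LT}, and \cite{DLSST} under stronger pinching conditions which are preserved by the Ricci flow. Since we only have Ricci pinching, we argue differently. In Section 4, we deduce a uniform lower bound for the Ricci curvature.

In Section 5, we remove the collapsing by passing to a torus bundle over $M$, following A.~Petrunin and W.~Tuschmann \cite{PT} (see also \cite{FR}). We then identify the limit of these bundles, using the results of \cite{BS1} and \cite{BS2}.

Throughout, $n \geq 4$, and we assume without loss of generality that $\alpha < 1/n$.

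\section{Smoothing by the Ricci flow}

We begin with a monotonicity formula for the linearized problem.

\begin{lemma}
\label{linear}
Let $S(t)$, $t \in (0,2]$, be symmetric two-tensors on $\mathbb{R}^n$ which solve the heat equation and are bounded on $\mathbb{R}^n \times [t_0,2]$ for each $t_0 > 0$. Put $s = \tr \, S$. Assume that $\mathrm{div} \, S = \frac{1}{2} \, ds$ and $S \geq a s g \geq 0$, where $0 < a < 1/n$. Then $t^{1-\gamma} \, s(0,t)$ is nondecreasing, where $\gamma = \frac{(n-2)a}{1-2a}$.
\end{lemma}

\textbf{Proof.}
Fix $t_0 > 0$, and let $H$ be the Euclidean heat kernel at time $t-t_0$. Write $S(t_0) = a s_0 g + P$, where $s_0 = s(\cdot,t_0)$. Then $P \geq 0$ and $\tr \, P = (1-na) s_0$. Since $D^2 H \geq -\frac{H}{2(t-t_0)} \, g$, the divergence condition gives
\[\partial_t s(0,t) = \int s_0 \, \Delta H = 2 \int \langle S(t_0),D^2 H \rangle \geq 2a \, \partial_t s(0,t) - \frac{1-na}{t-t_0} \, s(0,t).\]
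Thus $(t-t_0)^{1-\gamma} s(0,t)$ is nondecreasing. We now let $t_0 \to 0$. \\

\begin{proposition}
\label{smoothing}
Let $(M,g)$ be compact and non-flat, and assume (\ref{hyp}) with $\varepsilon \leq 1/2$. After rescaling $g$, the Ricci flow $g(t)$ exists on $[0,1]$, and for $t \in [\frac{1}{2},1]$ we have
\[\Ric \geq \tfrac{\alpha}{2} \, \scal \, g(t), \quad R + 2\varepsilon \, \scal \, I \in \cC, \quad c \leq \max_M \scal \leq 1, \quad |D^l R| \leq C_l.\]
The positive constants $c,C_l$ depend only on $n$, $\alpha$, and $l$. If $K \geq \delta \, \scal$ initially, we can also arrange that $K \geq \frac{\delta}{2} \, \scal$, with constants depending on $\delta$ as well.
\end{proposition}

\textbf{Proof.}
The curvature tensor evolves by $D_t R = \Delta R + Q(R)$, where $Q$ is quadratic. The scalar curvature is positive for $t > 0$, so the flow becomes singular in finite time. Put $m(t) = \max_M \scal_{g(t)}$.

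Let $\cK$ be the closed convex cone defined by (\ref{hyp}) with $\varepsilon = 1$. It contains $I$ in its interior. We can find positive constants $\varphi_0,\Lambda,A$ such that, whenever $R + \varphi \, \scal \, I \in \cK$ for some $\varphi \in [0,\varphi_0]$, we have
\begin{equation}
\label{pinch}
\Ric \geq \tfrac{\alpha}{2} \, \scal \, g \geq 0, \qquad |R| \leq \Lambda \, \scal, \qquad Q(R) + A \, \scal^2 I \in \cK.
\end{equation}
Let $\varphi(t) = A \int_0^t m$. The tensor $S = R + \varphi \, \scal \, I$ satisfies
\[(D_t - \Delta) S = [Q(R) + A \, \scal^2 I] + \big( 2\varphi \, |\Ric|^2 + A(m-\scal) \, \scal \big) \, I.\]
As long as $\varphi \leq \varphi_0$, the bracket lies in $\cK$ whenever $S$ does. The last term is a nonnegative multiple of $I$. By Hamilton's maximum principle \cite{Ha2}, we have $S \in \cK$, and hence (\ref{pinch}), as long as $\varphi \leq \varphi_0$.

Let $\eta > 0$ be small. As long as $\int_0^t m \leq \eta$, we have $m' \leq 2m^2$. Therefore
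\begin{equation}
\label{backward}
m(s) \geq \frac{m(t)}{1+2(t-s) \, m(t)} \qquad \text{for } s \leq t.
\end{equation}
Integrating in $s$ gives $t \, m(t) \leq 2\eta$. Since the curvature must eventually blow up, there is a time $T$ with $\int_0^T m = \eta$.

Next, let $\psi(t) = \exp(A' \int_0^t m)$ and $S' = R + \varepsilon\psi \, \scal \, I$. For small $\eta$ we have $\psi \leq 2$ on $[0,T]$, and so $|Q(R) - Q(S')| \leq C \varepsilon\psi \, \scal^2$. If $A'$ is large, it follows that $(D_t - \Delta) S' - Q(S') \in \cC$. The cone $\cC$ is invariant under the ODE $\frac{d}{dt} S' = Q(S')$ by \cite{BS1}. Hence $S' \in \cC$ on $[0,T]$.

Let $\gamma$ be as in Lemma \ref{linear} with $a = \alpha/2$, and put $\beta = \gamma/2$. Let $t_*$ be a point where $t^{1-\beta} m(t)$ attains its maximum on $[0,T]$. We claim that $t_* \geq T/2$ if $\eta = \eta(n,\alpha)$ is small enough.

Suppose not. Then we obtain a sequence of flows with $\eta \to 0$, which we rescale so that $t_* = 1$. They satisfy $q := m(1) \to 0$ and $m(t) \leq q \, t^{\beta-1}$ on $(0,2]$. We pull them back by the exponential map of $g(1)$ at a point where $\scal = q$. The pulled back flows converge to the Euclidean metric on $\mathbb{R}^n \times (0,2]$. By Shi's derivative estimates, the tensors $q^{-1} \Ric$ subconverge smoothly to a solution of the heat equation. By (\ref{pinch}) and the contracted Bianchi identity, the limit satisfies the assumptions of Lemma \ref{linear}. Its trace satisfies $s(0,1) = 1$ and $s(0,2) \leq 2^{\beta-1} < 2^{\gamma-1}$. This contradiction proves the claim.

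We fix such an $\eta$ and rescale so that $t_* = 1$. Then
\[\eta = \int_0^T m \leq m(1) \int_0^2 t^{\beta-1} \, dt.\]
Together with (\ref{backward}), this gives the lower bound for $m$. The upper bounds follow from $t \, m(t) \leq 2\eta$ and Shi's estimates. For the last assertion, we may assume $\delta < \frac{1}{n(n-1)}$, and we add the inequality $K \geq \delta \, \scal$ to the definition of $\cK$. \\

\section{Noncompact manifolds with pinched Ricci curvature}

The goal of this section is the following result.

\begin{proposition}
\label{compactness}
Let $X$ be a complete $n$-manifold with bounded, positive sectional curvature. If $R \in \cC$ and $\Ric \geq \alpha \, \scal \, g$, then $X$ is compact.
\end{proposition}

We use two facts about complete Ricci flows with bounded curvature and $R \in \cC$.
\begin{itemize}
\item[(A)] If all unit balls have volume at least $v$ initially, then the flow exists up to time $\tau(n,v) > 0$ and satisfies $|R| \leq C(n,v)/t$ \cite[Theorem 2]{BCW}. After decreasing $\tau$ and increasing $C$, it also satisfies $\inj \geq \sqrt{t/C}$ \cite[Lemma 3.4]{Lai}.
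\item[(B)] Brendle's Harnack inequality \cite{Br} implies that, for $0 < t_1 < t_2$,
\[t_1 \, \scal(x,t_1) \leq t_2 \, \scal(y,t_2) \, \exp \Big( \frac{d_{t_1}(x,y)^2}{2(t_2-t_1)} \Big).\]
\end{itemize}

Assume that $X$ is noncompact. By a theorem of Greene and Wu \cite{GW1}, there is a smooth, Lipschitz, strictly convex exhaustion function $f$ on $X$. Let $p$ be its minimum point, and normalize $f(p) = 0$. Put $r = d(p,\cdot)$, $B_\rho = \{r < \rho\}$, and $V(\rho) = \vol(B_\rho)$. By convexity, $cr \leq f \leq Cr$ for $r \geq 1$. In the proofs concerning $X$, constants may depend on $X$ and $f$.

The first lemma uses a Bochner formula for functions with one-sided Hessian bounds, in the spirit of \cite{Pe}.

\begin{lemma}
\label{annuli}
For large $\rho$, we have $\int_{B_{2\rho} \setminus B_\rho} \scal \leq C \rho^{-2} V(\rho)$. If $X$ has Euclidean volume growth, then this integral is $o(\rho^{n-2})$.
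\end{lemma}

\textbf{Proof.}
Let $\beta$ be the supremum of the Busemann functions of the rays issuing from $p$. Then $\beta$ is convex, and $\beta/r \to 1$ at infinity by Toponogov's theorem. Moreover, $D^2(r^2/2) \leq g$ in the barrier sense. We smooth $\beta_+^2/2$ and $r^2/2$ on $B_{5\rho}$ as in \cite{GW2}. Then we add a small multiple of $f$ to the first function, and multiply the second by a constant slightly less than $1$. This yields smooth functions $u,v$ on $B_{5\rho}$ with
\[D^2 u \geq 0, \qquad D^2 v \leq g, \qquad u = r^2/2 + o(\rho^2), \qquad v = r^2/2 + o(\rho^2).\]
Since $D^2(v-u) \leq g$ and $v-u = o(\rho^2)$, we have $|\nabla u - \nabla v| = o(\rho)$ on $B_{4\rho}$. By convexity, the derivative of $u$ along a geodesic lies between its backward and forward difference quotients. Applying this to the segment from $p$, and to the geodesic in direction $\nabla u$, we obtain $|\nabla u| = r + o(\rho)$ on $B_{4\rho}$. Integration against a cutoff function then gives
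\[\int_{B_{3\rho}} |D^2 u| \leq \int_{B_{3\rho}} \Delta u \leq C \, V(\rho).\]

We use the identity
\[\Ric(\nabla u,\nabla v) = \Delta u \, \Delta v - \langle D^2 u,D^2 v \rangle + \mathrm{div} \big( D^2 u (\nabla v) - \Delta u \, \nabla v \big).\]
If $P,P' \geq 0$, then $\tr P \, \tr P' \geq \langle P,P' \rangle$. Taking $P = D^2 u$ and $P' = g - D^2 v$, we find that $\Delta u \, \Delta v - \langle D^2 u,D^2 v \rangle \leq (n-1) \Delta u$.

Let $\chi \geq 0$ be smooth, supported in $(\frac{1}{8},3)$, and equal to $1$ on $[\frac{1}{4},\frac{5}{2}]$. Put $\phi(u) = \chi(u/\rho^2)$. In the following computation we omit errors of order $o(V(\rho))$. This allows us to replace $\nabla v$ by $\nabla u$, and $|\nabla u|^2$ by $2u$, on the right hand side:
\begin{align*}
\int \phi \, \Ric(\nabla u,\nabla v)
&\leq \int (n-1) \phi \, \Delta u + \phi' \, |\nabla u|^2 \Delta u - \phi' \, D^2 u(\nabla u,\nabla u) \\
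&= \int \big( (n-1)\phi + \tfrac{3}{2} \phi' \, |\nabla u|^2 \big) \Delta u + \tfrac{1}{2} \phi'' \, |\nabla u|^4 \\
&= \int \big( (n-1)\phi + 3u\phi' \big) \Delta u + 2u^2 \phi'' \\
&= -\int \big( 2(n+2) \, u\phi' + 4u^2\phi'' \big).
\end{align*}
On the support of $\phi$, the Ricci pinching gives $\Ric(\nabla u,\nabla v) \geq c\rho^2 \, \scal$ for large $\rho$. The right hand side is at most $C \, V(\rho)$. This proves the first assertion.

If $\rho^{-n} V(\rho)$ has a positive limit, then $\rho^{-n}$ times the right hand side converges to a multiple of
\[\int_0^\infty \big( 2(n+2) \, y\chi'(y) + 4y^2\chi''(y) \big) \, y^{n/2-1} \, dy.\]
This integral vanishes, as one sees by integrating by parts. \\

\begin{lemma}
\label{balls}
There is a sequence $\rho_j \to \infty$ such that $\int_{B_{\rho_j}} \scal \leq C \rho_j^{-2} V(\rho_j)$.
\end{lemma}

\textbf{Proof.}
The tensor $P = \frac{1}{2} \scal \, g - \Ric$ is divergence free. It is positive definite because $K > 0$. Hence, the flux of $P(\nabla f)$ through $\{f = s\}$ equals $\int_{\{f \leq s\}} \langle P,D^2 f \rangle$, which is at least $c > 0$ for $s \geq 1$. By the coarea formula,
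\[cs \leq \int_{\{s \leq f \leq 2s\}} P(\nabla f,\nabla f) \leq C \int_{\{s \leq f \leq 2s\}} \scal.\]
Lemma \ref{annuli} and volume doubling now imply that $V(\rho) \geq c\rho^3$ for large $\rho$. Therefore, we can choose $\rho_j \to \infty$ so that $\rho^{-5/2} V(\rho) \leq \rho_j^{-5/2} V(\rho_j)$ for all $\rho \in [1,\rho_j]$. The assertion follows by summing the estimate in Lemma \ref{annuli} over the radii $2^{-l} \rho_j$. \\

\begin{lemma}
\label{closed}
Let $N$ be a compact $n$-manifold with $R \in \cC$, $\mathrm{diam} \, N \leq 5$, and $\int_N \scal \leq \Lambda \, \vol(N)$. Then the Ricci flow exists up to time $\tau = \frac{1}{4\Lambda}$, and satisfies $|R| \leq C(n,\Lambda)/t$ on $(0,\tau]$.
\end{lemma}

\textbf{Proof.}
Since $0 \leq \Ric \leq \frac{1}{2} \scal \, g$, we have
\begin{equation}
\label{subsolution}
\partial_t \scal \leq \Delta \scal + \scal^2.
\end{equation}
Thus $\int \scal$ is nonincreasing, and $\vol_t(N) \geq (1-\Lambda t) \, \vol_0(N)$. The diameter is also nonincreasing. By volume comparison and (A), the flow cannot become singular before time $1/\Lambda$. At time $2\tau$, there is a point where $\scal \leq 2\Lambda$. The assertion now follows from (B). \\

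In the next lemma, we double a convex set as in \cite{CW}. We also lift the flow by the exponential map, a device used in \cite{DLSST}.

\begin{lemma}
\label{growth}
$X$ has Euclidean volume growth.
\end{lemma}

\textbf{Proof.}
Let $\rho = \rho_j$ be as in Lemma \ref{balls}. The mean curvature $H$ of the level sets of $f$ satisfies $H \, |\nabla f| \leq \Delta f$, and we have $\int_{B_\rho} \Delta f \leq C\rho^{-1} V(\rho)$. By the coarea formula, there is a sublevel set $\Omega$ of $f$ such that
\[B_{c\rho} \subset \Omega \subset B_\rho, \qquad \int_{\partial \Omega} H \leq C\rho^{-2} V(\rho).\]
Let $d$ be the signed distance from $\partial \Omega$, taken to be negative in $\Omega$. Let $\Gamma$ be a smooth convex curve in the half-plane $\{y_1 \leq 0\}$ which agrees with the two lines $y_2 = \pm 1$ for $y_1 \leq -1$. For small $\lambda > 0$, we define
\[N = \{(x,y) \in \Omega \times \mathbb{R}: (d(x)/\lambda,y/\lambda) \in \Gamma\}.\]
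This is a smooth compact hypersurface in $X \times \mathbb{R}$. Outside a strip of width $O(\lambda)$, it consists of two totally geodesic copies of a subset of $\Omega$. On the strip, the principal curvatures are $\kappa/\lambda$ and $\nu_1 \kappa_1,\hdots,\nu_1 \kappa_{n-1}$. Here $\kappa \geq 0$ is the curvature of $\Gamma$, $\nu_1 \geq 0$ is the first component of its outer normal, and $\kappa_a > 0$ are the principal curvatures of the level sets of $d$. By the Gauss equations, the curvature tensor of $N$ lies in $\cC$. Moreover, as $\lambda \to 0$,
\[\vol(N) \to 2 \, \vol(\Omega), \qquad \int_N \scal \to 2\int_\Omega \scal + 4\int_{\partial \Omega} H.\]
We fix a small $\lambda$ and rescale lengths by $\rho^{-1}$. Then $N$ satisfies the assumptions of Lemma \ref{closed}, with $\Lambda$ independent of $j$. It contains an isometric copy of the rescaled ball $B_{c\rho/2}$, whose center we again call $p$. Let $h(t)$, $t \in [0,\tau]$, be the Ricci flow on $N$.

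Choose $\theta \in (0,c/4)$, independent of $j$, so that $10\theta$ is less than the conjugate radius of $h(\tau)$. We pull the flow back by the exponential map $\pi$ of $h(\tau)$ at $p$, restricted to the ball of radius $10\theta$. Let $\tilde B_t(s)$ be the ball of radius $s$ about the origin at time $t$. Since $h(t)$ is nonincreasing, $\tilde B_0(\theta) \subset \tilde B_\tau(\theta)$ is relatively compact.

By the shrinking balls lemma \cite[Corollary 3.3]{ST}, the bound $|R| \leq C/t$ implies $\tilde B_t(\theta - C'\sqrt{t}) \subset \tilde B_0(\theta)$. Choose $t \leq \tau$, independent of $j$, so that $C'\sqrt{t} \leq \theta/2$. The metrics $h(t)$ and $h(\tau)$ are uniformly equivalent. Hence $\tilde B_0(\theta)$ contains $\tilde B_\tau(\theta')$ for some $\theta' > 0$ independent of $j$. As the volume form is nonincreasing, the $h(0)$-volume of $\tilde B_0(\theta)$ has a positive lower bound independent of $j$.

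We claim that $\pi$ is injective on $\tilde B_0(\theta)$. Two points with the same image determine a loop at $p$ of $h(0)$-length less than $2\theta$. The downward gradient flow of $f$ fixes $p$, does not increase lengths, and contracts the loop to $p$. All loops in this homotopy have $h(\tau)$-length less than $2\theta$, so the homotopy lifts under $\pi$. Therefore, the original loop lifts to a closed curve, and the two points coincide.

Consequently, $V(\theta\rho_j) \geq c\rho_j^n$. The assertion follows from volume comparison. \\

\textbf{Proof of Proposition \ref{compactness}.}
By Lemmas \ref{annuli} and \ref{growth}, we have $\int_{B_\rho} \scal = o(\rho^{n-2})$. Applying (A) at all scales, we see that the Ricci flow on $X$ exists for all time and satisfies $|R| \leq C/t$ and $\inj \geq \sqrt{t/C}$. Under these bounds, the fundamental solution of $\partial_t - \Delta - \scal$ from time $0$ to time $t$ is at most $Ct^{-n/2} \exp(-d_0^2/(Ct))$; see \cite[Section 3]{BCW}. Hence (\ref{subsolution}) gives
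\[t \, \scal(p,t) \leq C \, t^{1-n/2} \int_X e^{-r^2/(Ct)} \, \scal(\cdot,0) \, d\vol_0.\]
The right hand side tends to $0$ as $t \to \infty$. By (B), the left hand side is nondecreasing. Thus $\scal(p,t) = 0$ for all $t > 0$, contrary to $\scal(p,0) > 0$. \\

\section{A lower bound for the Ricci curvature}

We first record some local consequences of the strong maximum principle. Let $R_0$ denote the curvature tensor of constant holomorphic sectional curvature $4$.

\begin{lemma}
\label{smp}
Let $h(t)$ be a Ricci flow with $R \in \cC$ on a ball of dimension $n$, not necessarily complete. Fix a time in the interior of the time interval.
\begin{itemize}
\item[(i)] The metric is real analytic in normal coordinates.
\item[(ii)] The set of complex two-planes with zero complex sectional curvature is invariant under parallel transport.
\item[(iii)] If the holonomy group is $SO(n)$, then $K > 0$ wherever $\scal > 0$.
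\item[(iv)] Suppose that a local de~Rham factor has holonomy $U(m)$, and that its curvature tensor $R'$ has positive scalar curvature at a point. Then $R' - cR_0 \in \cC$ near that point for some $c > 0$.
\end{itemize}
\end{lemma}

\textbf{Proof.}
Statement (i) is proved in \cite{Ko}. Every complex two-plane is spanned by vectors $e_1+i\mu e_2$ and $e_3+i\lambda e_4$, where $\{e_1,e_2,e_3,e_4\}$ is orthonormal and $\lambda,\mu \in [0,1]$. Hence (ii) is \cite[Proposition 9]{BS2}. That proposition is stated for compact manifolds, but its proof applies Bony's maximum principle near a given curve and is purely local.

By (ii), a plane of zero curvature also has zero curvature for the average of the curvature tensor over the holonomy group. This average is a positive multiple of $I$ in case (iii), and of $R_0$ in case (iv). This proves (iii).

In case (iv), both $R'(z,w,\bar z,\bar w)$ and $R_0(z,w,\bar z,\bar w)$ are Hermitian forms in the $(1,1)$-part of $z \wedge w$, and the second form is positive definite. These $(1,1)$-parts are precisely the $m \times m$ matrices of rank at most $2$, so they form a closed cone. We have shown that the first form is positive on the nonzero elements of this cone. Statement (iv) follows by compactness. \\

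We also use Berger's theorem \cite[Theorem 3.4.1]{Joyce}, which does not require completeness, in the following form. A simply connected, irreducible manifold has holonomy $SO(n)$ or $U(n/2)$, unless it is locally symmetric, Ricci flat, or quaternionic-K\"ahler. In these three cases, it is Einstein.

From now on, $M_i$ is a sequence of compact, non-flat $n$-manifolds satisfying (\ref{hyp}) with $\alpha$ fixed and $\varepsilon_i \to 0$. Let $g_i(t)$ be the flows given by Proposition \ref{smoothing}, and put $g_i = g_i(\frac{3}{4})$. We pass to subsequences without further comment. Given points $x_i \in M_i$, we can pull the flows back by the exponential map of $g_i$ at $x_i$ to a ball of fixed size. The limit is a Ricci flow with $R \in \cC$, which we call a \textit{local limit}.

\begin{proposition}
\label{ricci}
There is a constant $c > 0$ such that $\Ric_{g_i} \geq c \, g_i$.
\end{proposition}

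\textbf{Proof.}
Let $p_i$ be a point where the scalar curvature of $g_i$ is maximal, and identify $T_{p_i} M_i$ with $\mathbb{R}^n$. For $v \in \mathbb{R}^n$, let $\bR_i(v)$ be the curvature tensor at $\exp_{p_i}(v)$, transported back to $p_i$ along the geodesic. The maps $\bR_i$ are locally uniformly Lipschitz, so they converge to a map $\bR: \mathbb{R}^n \to \cC$. We have $\scal \, \bR(0) > 0$, and $\Ric \, \bR(v) \geq a \, \scal \, \bR(v) \, g$ with $a = \alpha/2$. Applying Lemma \ref{smp}(i) to the local limits along a geodesic, we see that $s \mapsto \bR(sv)$ is real analytic.

If $\scal \, \bR$ has a positive lower bound on $\mathbb{R}^n$, then the argument of Myers bounds the diameter of $M_i$, and we are done. We distinguish three cases, according to the local limit at $p_i$.

\textit{Case 1:} The local limit is Einstein. By analyticity, $\scal \, \bR$ is constant.

\textit{Case 2:} The local limit is reducible, with splitting $\mathbb{R}^n = W_1 \oplus W_2$. Then
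\[\bR(v_1+v_2) = \bR(v_1)|_{W_1} \oplus \bR(v_2)|_{W_2}\]
for small $v_j \in W_j$. By analyticity along rays, this holds for all $v_j \in W_j$. Using the Ricci pinching at $v_1$ and at $0$, we obtain
\begin{align*}
\scal \, \bR(v_1+v_2) &\geq \scal (\bR(v_1)|_{W_1}) \geq a \, \scal \, \bR(v_1) \\
&\geq a \, \scal(\bR(0)|_{W_2}) \geq a^2 \, \scal \, \bR(0).
\end{align*}

\textit{Case 3:} The local limit has holonomy $SO(n)$ or $U(n/2)$. By Lemma \ref{smp}, $\bR(0)$ has positive sectional curvature. Applying part (ii) of that lemma along geodesics, we see that every $\bR(v)$ does. Thus, for each $\ell$, there is $\kappa(\ell) > 0$ such that $K \geq \kappa(\ell)$ on $B(p_i,\ell)$ for large $i$. If the diameters are bounded, we are done.

Suppose that $\mathrm{diam} \, M_i \to \infty$. We claim that $\inj(p_i)$ is bounded from below. Then $(M_i,g_i,p_i)$ converges to a noncompact manifold, in contradiction with Proposition \ref{compactness}. The proof of the claim adapts a classical argument for open manifolds of positive curvature (compare \cite{CKL}).

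The pointed Gromov--Hausdorff limit of $(M_i,p_i)$ is a noncompact Alexandrov space $(Y,p)$ of nonnegative curvature. By Toponogov's theorem, we can choose $\ell \geq 10$ so that each point at distance $\ell$ from $p$ lies within distance $\ell/2$ of $\gamma(\ell)$, for some ray $\gamma$ issuing from $p$. For $\rho$ much larger than $\ell$, define
\[\beta_i = \rho - d(\cdot,M_i \setminus B(p_i,\rho)).\]
Then $\beta_i(p_i) = 0$, and $\beta_i \geq \ell/2 - 1 - o(1) > 1$ on $\partial B(p_i,\ell)$.

We apply the second variation formula with a linearly decaying field. On $B(p_i,\ell+1)$, it gives the lower bound $\frac{1}{4} \kappa(\ell+2) - (\rho-\ell-1)^{-1}$ for the Hessian of $\beta_i$, in the barrier sense, in the directions orthogonal to a minimizing segment. We fix $\rho$ so that this number is positive. Then $e^{\beta_i}$ is strictly convex on $B(p_i,\ell+1)$ for large $i$.

Let $x$ minimize the injectivity radius on the compact set $\Omega = \{\beta_i \leq 1\} \cap B(p_i,\ell)$. Suppose that $\inj(x)$ is less than $1/2$ and less than the conjugate radius. Then there is a geodesic loop of length $2 \, \inj(x)$ at $x$. By convexity, it stays in $\Omega$. Its midpoint therefore also minimizes the injectivity radius on $\Omega$. By Klingenberg's lemma, the loop is a closed geodesic. This contradicts strict convexity, and proves the claim. \\

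\section{Proof of the main theorem}

By Proposition \ref{ricci}, the universal covers $\tilde M_i$ are compact and have uniformly bounded diameter.

\begin{lemma}
\label{harmonic}
Let $F_i$ be a harmonic two-form on $\tilde M_i$ such that $|F_i|^2$ has mean value $1$. Then all covariant derivatives of $F_i$ are uniformly bounded, and $\sup |DF_i| \to 0$.
\end{lemma}

\textbf{Proof.}
The mean value inequality bounds $\sup |F_i|$. Interior elliptic estimates in the exponential charts then bound all derivatives. If $R \in \cC$, the curvature term in the Bochner formula for two-forms is nonnegative; see \cite{MW}, applied to the product with $\mathbb{R}$ if $n$ is odd. Hence, the mean value of $|DF_i|^2$ is $O(\varepsilon_i)$. Since $|DF_i|$ is uniformly Lipschitz, volume comparison implies that $\sup |DF_i| \to 0$. \\

In particular, $b = b_2(\tilde M_i)$ is bounded, and we may assume that it is constant. Let $\pi: P_i \to \tilde M_i$ be the principal bundle, with fiber a torus $T_i$ of dimension $b$, whose Chern classes form a basis of $H^2(\tilde M_i;\mathbb{Z})$. By the homotopy sequence, $P_i$ is simply connected and $\pi_2(P_i)$ is finite.

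Choose a connection with harmonic curvature. Let $\theta^1_i,\hdots,\theta^b_i$ be real linear combinations of its components such that $d\theta_i^a = \pi^* F_i^a$, where the forms $F_i^a$ are orthonormal in the mean. By Lemma \ref{harmonic}, we have $\langle F_i^a,F_i^{a'} \rangle \to \delta_{aa'}$ uniformly. For $\sigma > 0$, we define
\[G_i = \pi^* g_i + \sigma^2 \sum_a \theta_i^a \otimes \theta_i^a.\]
On horizontal vectors, the Ricci tensor of $G_i$ equals
\[\Ric_{g_i}(Y,Y') - \frac{\sigma^2}{2} \sum_a \langle \iota_Y F_i^a,\iota_{Y'} F_i^a \rangle.\]
In the natural orthonormal vertical frame, it equals $\frac{\sigma^2}{2} \langle F_i^a,F_i^{a'} \rangle$. The mixed terms vanish because the $F_i^a$ are coclosed. We fix $\sigma$ small. Then $G_i$ has a uniform positive lower bound for the Ricci curvature, and uniform bounds for all derivatives of the curvature tensor.

Petrunin and Tuschmann \cite{PT} proved that a compact, simply connected manifold with finite $\pi_2$, $K \leq 1$, and $\Ric \geq \delta > 0$ has injectivity radius bounded below in terms of $\delta$ and the dimension. We may therefore identify each $P_i$ with a fixed manifold $E$ in such a way that $G_i$, $\theta_i^a$, and $\pi^* g_i(t)$ converge smoothly to limits $G$, $\theta^a$, and $h(t)$. Note that $\pi_1(E) = 0$ and $H^2(E;\mathbb{R}) = 0$.

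The vertical fields dual to the $\theta_i^a$ converge to commuting, pointwise independent Killing fields. They span a $b$-dimensional subalgebra $\mathfrak{r}$ of the Lie algebra of $\Isom(E,G)$, and define a Riemannian foliation. On each local leaf space, $h(t)$ is a Ricci flow with $R \in \cC$. The metric $h = h(\frac{3}{4})$ has positive Ricci curvature, and the forms $F^a = d\theta^a$ are parallel and orthonormal. Let $Z$ be the compact subgroup of $\Isom(E,G)$ which normalizes $\mathfrak{r}$.

\begin{proposition}
\label{model}
There is a $Z$-invariant metric which makes $E$ a model space, in such a way that $\zeta_1,\hdots,\zeta_b$ form a basis of $\mathfrak{r}$. The group $Z$ permutes the fields $\pm\zeta_j$.
\end{proposition}

\textbf{Proof.}
The Levi-Civita connections of the local leaf spaces define a connection on the horizontal bundle $\mathcal{H}$. The leaf spaces are analytic and $E$ is simply connected. Hence, the holonomy group of $\mathcal{H}$ coincides with the local holonomy group at any point \cite[Chapter II, Section 10]{KN}. Let $\mathcal{H} = \mathcal{H}_1 \oplus \hdots \oplus \mathcal{H}_k$ be the de~Rham decomposition. Since $\Ric > 0$, no factor is Ricci flat. Therefore, the parallel horizontal two-forms are spanned by the K\"ahler forms of those factors which are K\"ahler.

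Let $\omega$ be a parallel horizontal two-form orthogonal to all the $F^a$. Then $\omega$ is closed on $E$. The horizontal part of its divergence vanishes, since the leaves are totally geodesic. The vertical components of the divergence are multiples of $\langle \omega,F^a \rangle$. Thus $\omega$ is harmonic, and so $\omega = 0$.

It follows that there are exactly $b$ K\"ahler factors, say $\mathcal{H}_1,\hdots,\mathcal{H}_b$. Their K\"ahler forms satisfy $2\omega_j = d\eta^j$ for a unique basis $\eta^1,\hdots,\eta^b$ of the span of the $\theta^a$. Let $\zeta_1,\hdots,\zeta_b$ be the dual basis of $\mathfrak{r}$. The group $Z$ preserves $h$, and it permutes the subbundles $\mathcal{H}_j$ and the forms $\pm\eta^j$. Hence, it permutes the fields $\pm\zeta_j$ and preserves the metric
\[G' = h + s^2 \sum_{j=1}^b \eta^j \otimes \eta^j,\]
where $s > 0$ will be chosen small.

Locally, we can write $\eta^j = dy_j + \beta_j$, where $\beta_j$ is a one-form on the $j$-th factor of the leaf space. Thus $G'$ is locally a product. By de~Rham's theorem, $(E,G') = E_1 \times \hdots \times E_k$, where $TE_j = \mathcal{H}_j \oplus \mathbb{R}\zeta_j$ for $j \leq b$, and $TE_j = \mathcal{H}_j$ for $j > b$. Each $E_j$ is compact and simply connected. There are three types of factors.

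\textit{Case 1:} $j > b$. Then $E_j$ is irreducible, has $R \in \cC$, and is not K\"ahler. In particular, its dimension is at least $3$. By \cite[Proposition 11]{BS2}, or by \cite{Ha1} in dimension $3$, either $E_j$ is symmetric, or the normalized Ricci flow on $E_j$ converges to a round metric.

\textit{Case 2:} $j \leq b$, and $\mathcal{H}_j$ has holonomy $U(m)$. Up to scaling, $E_j$ is a Sasakian manifold. (Sasakian lifts of K\"ahler metrics were used for a related purpose in \cite{HS}.) Let $R_j$ be the transverse curvature tensor. By O'Neill's formulas, the curvature tensor of $E_j$ equals
\[s^2 I + (R_j - s^2 R_0),\]
where the second term is extended by zero in the direction $\zeta_j$. By Lemma \ref{smp}(iv) and compactness, the second term lies in $\cC$ for small $s$. Hence $E_j$ has positive complex sectional curvature. By \cite{BS1}, or by \cite{Ha1} in dimension $3$, the normalized Ricci flow on $E_j$ converges to a round metric.

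\textit{Case 3:} $j \leq b$, and the holonomy of $\mathcal{H}_j$ is not $U(m)$. By Berger's theorem, the transverse metric is locally isometric to an irreducible Hermitian symmetric space of compact type. The equation $d\eta^j = 2\omega_j$ determines $\eta^j$ locally up to a gauge transformation. Hence $E_j$ is locally isometric to the simply connected circle bundle over this symmetric space, with a homogeneous connection metric. Both manifolds are complete, simply connected, and analytic, so they are isometric. The isometry takes $\zeta_j$ to a generator of the circle action.

In Case 2, and for the non-symmetric factors in Case 1, we replace the metric by the limit of the normalized Ricci flow. This operation commutes with isometries. Therefore, $Z$ still acts by isometries, and the $\zeta_j$ are still Killing fields. \\

\textbf{Proof of Theorem \ref{main} and Theorem \ref{sharp}(i).}
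It suffices to describe a subsequence of the sequence $M_i$ considered above. Each deck transformation of $\tilde M_i$ preserves the lattice of integral harmonic two-forms, as well as their $L^2$ inner product. On a simply connected manifold, a torus bundle with connection is determined up to isomorphism by its curvature. Hence, each deck transformation lifts to an isometry of $(P_i,G_i)$ which normalizes $T_i$. These lifts form a compact group $L_i$ with identity component $T_i$. It acts freely on $P_i$, and the quotient is $M_i$.

We now use two conjugation theorems. Since $G_i \to G$ smoothly, Ebin's slice theorem \cite{Eb} gives diffeomorphisms of $E$, converging to the identity, which conjugate $\Isom(E,G_i)$ into $\Isom(E,G)$. We may thus assume that $L_i \subset \Isom(E,G)$ and $\Lie(T_i) \to \mathfrak{r}$. Since $L_i$ normalizes $\Lie(T_i)$, it lies in any given neighborhood of $Z$ when $i$ is large. By the theorem of Montgomery and Zippin \cite{MZ}, such subgroups can be conjugated into $Z$ by elements converging to the identity. So we may assume that $L_i \subset Z$. Theorem \ref{main} now follows from Proposition \ref{model}.

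If $M_i$ is simply connected, then $L_i = T_i$ lies in the identity component $Z_0$ of $Z$. We conjugate $T_i$, within $Z_0$, into a fixed maximal torus $\mathbb{T}$. Since $Z_0$ centralizes $\mathfrak{r}$, we still have $\Lie(T_i) \to \mathfrak{r}$. \\

\textbf{Proof of Theorem \ref{sharp}(ii).}
Note that $\mathfrak{r} \subset \Lie(\mathbb{T})$. Consider a spherical factor $E_j$ with $j \leq b$. In suitable complex coordinates, $\zeta_j$ generates the flow $z \mapsto e^{itW} z$, where $W$ is diagonal with positive entries. We identify $E_j$ radially with the ellipsoid $\langle Wz,z \rangle = 1$, and give it the induced metric. This metric is $\mathbb{T}$-invariant.

The horizontal space at $z$ is the complex orthogonal complement of $Wz$. On this space, the second fundamental form is the positive Hermitian form $q = \langle W\cdot,\cdot \rangle/|Wz|$, and the integrability tensor is given, up to sign, by $q(J\cdot,\cdot)$. By the formulas of Gauss and O'Neill, the transverse curvature tensor is the pull-back of $R_0$ under $q^{1/2}$. It therefore lies in $\cC$ and has positive Ricci curvature.

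We keep the given metrics on the other factors. Then the transverse curvature tensor of the foliation of $E$ defined by $\mathfrak{r}$ lies in $\cC$ and has positive Ricci curvature. The tangent distributions of the $T_i$-orbits converge smoothly to that of this foliation. By O'Neill's formula, the curvature tensors of $E/T_i$ converge uniformly to the transverse curvature tensor. This implies the assertion. \\

\textbf{Proof of Corollary \ref{pinched}.}
The condition $K \geq \delta \, \scal$ implies Ricci pinching, so the preceding argument applies to any sequence with $\varepsilon_i \to 0$. By the last statement in Proposition \ref{smoothing}, the local leaf spaces have positive sectional curvature. Hence $k = 1$, and Case 3 in the proof of Proposition \ref{model} does not occur.

If $b = 0$, then $E$ is a symmetric space of positive curvature, and $L_i$ is finite. If $b = 1$, then $E$ is a round sphere, and $T_i$ is a circle acting freely and linearly. This action is conjugate to the Hopf action, so $E/L_i$ is locally isometric to $\mathbb{CP}^m$.

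Finally, suppose that the sectional curvatures at a point lie in the interval $[\kappa,(4+\varepsilon)\kappa]$, where $\kappa \geq 0$ and $\varepsilon \leq 1$. Then $K \geq \scal/(5n(n-1))$. Moreover, $R + \frac{\varepsilon}{3} \kappa I$ is weakly $1/4$-pinched, and so lies in $\cC$ by \cite{BS1}. Since $\kappa \leq \scal$, the second assertion follows from the first.

\end{document}
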